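\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\hor}{\mathrm{hor}}
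\newcommand{\ver}{\mathrm{ver}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hl}{\hat\lambda}

\title{The Flex Surface and Doubly Stochastic Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32G15; 30F35; 30F60}

\begin{document}

\begin{abstract}
We determine the Fuchsian groups that uniformize the curves in the flex surface of McMullen, Mukamel and Wright, a totally geodesic surface in $\calM_{1,3}$ that is not a covering construction. In suitable coordinates its Teichm\"uller space is the open Birkhoff polytope of doubly stochastic $3\times3$ matrices. Equivalently, it is cut out by two linear relations between lengths of simple closed geodesics. Finally, we characterize the quadratic differentials that generate geodesics in the flex surface, and hence the gothic locus, by a combinatorial condition on their two foliations.
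\end{abstract}

\maketitle

\section{Introduction}

The passage from an algebraic curve to its Fuchsian group is transcendental. For a subvariety of moduli space given by equations, one can rarely say which Fuchsian groups lie over it. The classical exceptions come from coverings of hyperbolic orbifolds, for instance from curves with automorphisms (see \cite{BuserSilhol}).

Covering constructions are also the standard examples of subvarieties that are totally geodesic for the Teichm\"uller metric. McMullen, Mukamel and Wright \cite{MMW} found the first example of dimension greater than one that is not of this kind. It is the \emph{flex surface} $F\subset\calM_{1,3}$, defined through the projective geometry of plane cubics. A component $\calT_F$ of its preimage in $\calT_{1,3}$ behaves like a Teichm\"uller space of its own, and the quadratic differentials tangent to it give rise to the gothic locus in genus four. Two further surfaces were constructed in \cite{EMMW}. Wright \cite{Wright} proved that higher dimensional totally geodesic submanifolds are algebraic and finite in number, and Arana-Herrera and Wright \cite{AHW} studied their coarse geometry. The Teichm\"uller curves in the gothic locus were investigated in \cite{MoellerTorres}.

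In this paper, we solve the problem of finding the Fuchsian groups over $F$. We know of no earlier explicit description of them. The definition of $F$ gives no direct access to these groups: it involves a map of degree three to $\PP^1$ with punctures and non-punctures in the same fiber, which is not a covering of hyperbolic orbifolds.

The torus has a triangulation $\Delta$ by six equilateral triangles with three vertices $P_1,P_2,P_3$, such that any two vertices are joined by one edge in each of the three directions. Let $a_i,b_i,c_i$ be the edges of direction $i$ that miss $P_1,P_2,P_3$, respectively. Given a hyperbolic metric with cusps at the vertices and a horocycle around each cusp, we use the same letters for the $\lambda$-lengths of the edges and form the matrix
\begin{equation}\label{eq:matrix}
m=\begin{pmatrix} b_1c_1&a_1c_1&a_1b_1\\ b_2c_2&a_2c_2&a_2b_2\\ b_3c_3&a_3c_3&a_3b_3\end{pmatrix}.
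\end{equation}
For exactly one choice of horocycles all column sums are equal to $1$. This identifies $\calT_{1,3}$ with the space of positive matrices with column sums $1$. Our first main result reads as follows.

\begin{theo}[Theorem~\ref{theo:main}]\label{theo:1}
The locus where the row sums of $m$ are also equal to $1$ is an irreducible component $\calT_F$ of the preimage of the flex surface in $\calT_{1,3}$.
\end{theo}

Thus a hyperbolic torus with three cusps lies in $F$ if and only if it has an ideal triangulation of type $\Delta$ whose matrix is doubly stochastic. Corollary~\ref{coro:markov} rewrites this condition as an equation of Markov type. It can also be expressed by closed geodesics alone.

\begin{theo}[Theorems~\ref{theo:lengths} and~\ref{theo:main}]\label{theo:2}
There are explicit simple closed curves $\alpha,\beta,\beta',\beta''$ such that $\calT_F\subset\calT_{1,3}$ is defined by the two equations
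\[ \ell_\beta=2\ell_\alpha,\qquad \ell_{\beta'}=\ell_{\beta''} \]
between hyperbolic lengths.
\end{theo}

Lastly, we turn to flat geometry. For a measured foliation $\mu$, let $W(\mu)$ be obtained from \eqref{eq:matrix} by replacing each product of two edges by the sum of their intersection numbers with $\mu$. A \emph{diagonal} of a $3\times3$ matrix is a set of three positions, one in each row and column. We call a matrix \emph{balanced} if every entry is a smallest entry of at least one of the two diagonals through it.

\begin{theo}[Theorem~\ref{theo:gothic}]\label{theo:3}
A non-zero integrable quadratic differential on a marked torus with three punctures generates a Teichm\"uller disc in $\calT_F$ if and only if the matrices $W$ of its horizontal and its vertical foliation are both balanced.
\end{theo}

In Section~\ref{sec:birkhoff}, we show that the doubly stochastic locus $\calB$ is invariant under a simultaneous twist along $\alpha$ and $\beta$. In Section~\ref{sec:flex}, we find the same twist in the monodromy of $F$. It follows in Section~\ref{sec:earthquakes} that $\calB$ and $\calT_F$ have the same measured laminations at infinity. The step from infinity to the interior is made in Section~\ref{sec:grafting}. Grafting the surfaces in $\calB$ produces a complex fourfold of projective structures over the threefold $\calT_{1,3}$. Its fibers have positive dimension and are therefore unbounded. So every point of $\calB$ can be recognized from data at infinity.

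The proof uses the theorem of \cite{MMW} that $F$ is totally geodesic. We do not express the matrix $m$ in terms of the coefficients of the cubic. The dimension count needs $F$ to be a hypersurface, so it does not apply to the two surfaces of \cite{EMMW}.

\section{Hyperbolic tori with three cusps}\label{sec:birkhoff}

This section is elementary. We introduce the doubly stochastic locus and derive the length relations that hold on it.

\subsection{Preliminaries about $\lambda$-lengths}

We refer to Penner \cite{Penner} for the following facts. Fix a horocycle around each cusp of a hyperbolic surface of finite area. The $\lambda$-length of an ideal arc $e$ is $\lambda_e=\exp(d/2)$, where $d$ is the signed length of its geodesic representative between the horocycles. Horocycles in the hyperbolic plane correspond to non-zero vectors $\pm v\in\RR^2$, and in this model $\lambda=|\det(v,w)|$. The $\lambda$-lengths of the edges of an ideal triangulation are global real analytic coordinates for the marked metric together with the horocycles. They satisfy the Ptolemy relation in every ideal quadrilateral. In an ideal triangle with sides $e,e',e''$, the horocyclic arc in the corner opposite to $e$ has length
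\begin{equation}\label{eq:corner}
\frac{\lambda_e}{\lambda_{e'}\lambda_{e''}}.
\end{equation}

Let $e$ be a simple arc between two different cusps, whose horocycles have lengths $h$ and $h'$. Then $\hl_e=\lambda_e\sqrt{hh'}$ is its $\lambda$-length for horocycles of length one. Denote by $\beta_e$ the boundary of a neighborhood of $e$ and its endpoints. The holonomy of $\beta_e$ is the product of two parabolic elements, which can be normalized to $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\-\hl_e^2&1\end{smallmatrix}\right)$. Its trace is $2-\hl_e^2$, and therefore
\begin{equation}\label{eq:loop}
\hl_e=2\cosh(\ell_{\beta_e}/4).
\end{equation}

\subsection{The Birkhoff locus}

Let $\zeta=e^{2\pi i/3}$ and let $X_0$ be the torus $\CC/\sqrt{-3}\,\ZZ[\zeta]$, punctured at the three points $P_1=0$, $P_2=-1$, $P_3=1$ that come from $\ZZ[\zeta]$. We write $\calT=\calT_{1,3}$ for its Teichm\"uller space. Mapping classes are allowed to permute the punctures, and the marked points in $\calM_{1,3}$ are unordered.

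The unit segments between lattice points form the triangulation $\Delta$. The directions $1,2,3$ are those of angle $0,\pi/3,2\pi/3$. The six triangles have the sides $a_i,b_j,c_k$ with $\{i,j,k\}=\{1,2,3\}$. In counterclockwise order, starting at angle $0$, the edges are
\[ b_1,c_2,b_3,c_1,b_2,c_3\quad\text{around }P_1,\qquad c_1,a_2,c_3,a_1,c_2,a_3\quad\text{around }P_2. \]

The matrix $m$ in \eqref{eq:matrix} determines the nine $\lambda$-lengths, and every positive matrix occurs. A change of horocycles multiplies its columns by three arbitrary positive numbers. We call the horocycles \emph{normalized} if all column sums are $1$. In this way, $\calT$ is identified with a product of three open triangles. The cross-ratio of the quadrilateral around the edge in row $i$ and column $k$ is $m_{i+1,k}/m_{i-1,k}$, with indices modulo $3$. In particular, the holonomy in $\PGL(2,\RR)$ can be written as a rational function of $m$ with rational coefficients.

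\begin{defi}
The \emph{Birkhoff locus} $\calB\subset\calT$ is the set of points at which the matrix $m$ of the normalized horocycles is doubly stochastic, that is,
\begin{equation}\label{eq:rows}
a_ib_i+b_ic_i+c_ia_i=1,\qquad i=1,2,3.
\end{equation}
\end{defi}

It is a closed submanifold of $\calT$ diffeomorphic to $\RR^4$. The automorphism group $G$ of $X_0$ is generated by $z\mapsto z+1$ and $z\mapsto-\zeta z$. It preserves $\Delta$, is transitive on the edges, and acts on $m$ by permutations of rows and columns. Hence $G$ preserves $\calB$, and $X_0\in\calB$ is the point where all entries are $1/3$.

We now define the curves of Theorem~\ref{theo:2}. Let $\alpha$ be the image of the line $\mathrm{Re}\,z=1/4$. It is obtained from the closed path $c_2\cup c_3$ by pushing it off $P_1$ and $P_2$ to the side away from $c_1$. Let $\beta=\beta_{c_1}$. The curves $\alpha$ and $\beta$ are disjoint, and the edge $a_1$, traversed from $P_3$ to $P_2$, crosses first $\alpha$ and then $\beta$, once each. Consider the following two arcs starting at $P_3$.
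\begin{itemize}
\item The arc $f'$ follows $b_2$ and then $c_2$, and is pushed off $P_1$ to the right. It arises from $a_1$ by turning left at $\alpha$ and going once around $\alpha$.
\item The arc $f''$ follows $a_1$ and then $c_1$, and is pushed off $P_2$ to the left. It arises from $a_1$ by turning left at $\beta$ and going halfway around $\beta$.
\end{itemize}
We put $\beta'=\beta_{f'}$ and $\beta''=\beta_{f''}$.

\begin{prop}\label{prop:identities}
At every point of $\calB$, the three normalized horocycles have the same length
\begin{equation}\label{eq:h}
h=\frac{1+c_1^2+c_2^2+c_3^2}{c_1c_2c_3}.
\end{equation}
Moreover, $\ell_\beta=2\ell_\alpha$ and $\ell_{\beta'}=\ell_{\beta''}$.
\end{prop}

\begin{proof}
\emph{The horocycles:} Let $\{i,j,k\}=\{1,2,3\}$. By \eqref{eq:corner} and \eqref{eq:rows}, the two corners at $P_1$ adjacent to $b_i$ have total length
\begin{equation}\label{eq:pair}
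\frac{a_j}{b_ic_k}+\frac{a_k}{b_ic_j}=\frac{1-a_ic_i}{b_ic_jc_k}=\frac{a_i+c_i}{c_jc_k}.
\end{equation}
In the same way, the two corners at $P_2$ adjacent to $a_i$ have total length $(b_i+c_i)/(c_jc_k)$. Summing over $i$ and using $\sum a_ic_i=\sum b_ic_i=1$, we see that the horocycles around $P_1$ and $P_2$ both have length \eqref{eq:h}. By the symmetry under $G$, any two of the horocycles have the same length.

\emph{The first relation:} Flip the edges $a_1$ and $b_1$. The new edges are vertical loops at $P_1$ and $P_2$. By \eqref{eq:corner} and \eqref{eq:pair}, their $\lambda$-lengths are $b_1+c_1$ and $a_1+c_1$. They bound an annulus with core curve $\alpha$, triangulated by $c_2$ and $c_3$. Let $c'$ be the flip of $c_2$ in this annulus. The Ptolemy relation and \eqref{eq:rows} give
\[ c_2c'=c_3^2+(a_1+c_1)(b_1+c_1)=1+c_1^2+c_3^2. \]
The arcs $c_2$ and $c'$ are the images of $c_3$ under the Dehn twist about $\alpha$ and its inverse. Hence the identity $g+g^{-1}=\mathrm{tr}(g)$ for the holonomy $g\in\mathrm{SL}(2,\RR)$ of $\alpha$ yields $c_2+c'=2\cosh(\ell_\alpha/2)\,c_3$. Together with \eqref{eq:loop}, we obtain
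\[ 2\cosh(\ell_\alpha/2)=\frac{1+c_1^2+c_2^2+c_3^2}{c_2c_3}=hc_1=2\cosh(\ell_\beta/4). \]

\emph{The second relation:} The arc $f'$ passes three corners at $P_1$, namely the one between $b_2$ and $c_3$ and the two adjacent to $b_1$. The arc $f''$ passes three corners at $P_2$, namely the one between $a_1$ and $c_3$ and the two adjacent to $a_2$. Therefore,
\[ \lambda_{f'}=b_2c_2\Bigl(\frac{a_1}{b_2c_3}+\frac{a_1+c_1}{c_2c_3}\Bigr),\qquad
\lambda_{f''}=a_1c_1\Bigl(\frac{b_2}{a_1c_3}+\frac{b_2+c_2}{c_1c_3}\Bigr). \]
Both expressions are equal to $(a_1b_2+a_1c_2+b_2c_1)/c_3$. As all horocycles have the same length, $\hl_{f'}=\hl_{f''}$, and we conclude by \eqref{eq:loop}.
\end{proof}

\subsection{Invariance under a twist flow}

Let $\tau$ be the product of the Dehn twist about $\alpha$ and the half twist about the arc $c_1$, both of the same handedness. For $Y\in\calT$, denote by $Y(s,t)$ the result of twisting $Y$ to the left by the distance $s$ along $\alpha$ and by the distance $t$ along $\beta$.

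\begin{theo}\label{theo:lengths}
The Birkhoff locus is defined in $\calT$ by the equations $\ell_\beta=2\ell_\alpha$ and $\ell_{\beta'}=\ell_{\beta''}$. It is invariant under the flow $Y\mapsto Y(t,t)$ and under $\tau$.
\end{theo}

\begin{proof}
Lift $a_1$ to the universal cover of $Y$, and let $v,w\in\RR^2$ represent the lifts of the horocycles of length one at its ends. The lift crosses one lift of $\alpha$ and one lift of $\beta$. Write the translations along these two geodesics as
\[ g_s=e^{s/2}R_++e^{-s/2}R_-,\qquad k_t=e^{t/2}S_++e^{-t/2}S_-, \]
where $R_\pm$ and $S_\pm$ are the projections to the eigenlines. Then $\hl_{a_1}(Y(s,t))$ is the absolute value of
\begin{equation}\label{eq:expansion}
\det(v,g_sk_tw)=C_{++}e^{(s+t)/2}+C_{+-}e^{(s-t)/2}+C_{-+}e^{(t-s)/2}+C_{--}e^{-(s+t)/2},
\end{equation}
with $C_{\pm\pm}=\det(v,R_\pm S_\pm w)$. The six endpoints of the three geodesics are distinct, so none of the four coefficients vanishes. The function \eqref{eq:expansion} has no zero on $\RR^2$, and each of its terms dominates the others somewhere. Hence the coefficients have the same sign, which we may assume to be positive. The smooth function $\rho=\log(C_{+-}/C_{-+})$ on $\calT$ satisfies
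\begin{equation}\label{eq:rho}
\rho(Y(s,t))=\rho(Y)+s-t.
\end{equation}

The pair of pants bounded by $\beta$ has an isometric involution that exchanges the cusps and rotates $\beta$ by half its length. So twisting along $\beta$ by $\ell_\beta/2$ amounts to a change of marking by the half twist. This gives
\[ \hl_{f'}(Y)=\hl_{a_1}(Y(\ell_\alpha,0)),\qquad \hl_{f''}(Y)=\hl_{a_1}(Y(0,\ell_\beta/2)). \]
On the hypersurface $\calH=\{\ell_\beta=2\ell_\alpha\}$, formula \eqref{eq:expansion} now shows
\[ \hl_{f'}-\hl_{f''}=2\sinh(\ell_\alpha/2)\,(C_{+-}-C_{-+}). \]
Thus the two length equations define the set $\calB'=\calH\cap\{\rho=0\}$.

In Fenchel--Nielsen coordinates, $\calH\cong\RR^5$. By \eqref{eq:rho}, $\calB'$ is a smooth hypersurface in $\calH$ and $\calH\cong\calB'\times\RR$. So $\calB'$ is a connected manifold of dimension four. By Proposition~\ref{prop:identities}, it contains the closed four-dimensional submanifold $\calB$, and hence $\calB'=\calB$. The invariance under the flow follows from \eqref{eq:rho}. Finally, $Y(\ell_\alpha,\ell_\alpha)$ and $Y(-\ell_\alpha,-\ell_\alpha)$ are the images of $Y\in\calH$ under $\tau^{\pm1}$.
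\end{proof}

\section{The flex surface}\label{sec:flex}

In this section, we recall the flex surface and show that a subgroup of finite index in its modular group preserves $\calB$.

\subsection{Definition}

\begin{defi}[\cite{MMW}]
The \emph{flex surface} $F\subset\calM_{1,3}$ consists of the pairs $(A,P)$ for which there is a map $\pi\colon A\to\PP^1$ of degree three, such that $P$ is linearly equivalent to a fiber of $\pi$, and the fiber through each $x\in P$ has the form $x+2x'$.
\end{defi}

\begin{theo}[\cite{MMW}, see also \cite{Wright}]\label{theo:MMW}
The locus $F$ is an irreducible closed subvariety of dimension two. It is totally geodesic: each irreducible component of its preimage in $\calT$ is a complex submanifold that contains the Teichm\"uller disc through any two of its points.
\end{theo}

\subsection{A family of cubics and its monodromy}

Let $U\subset\CC^3$ be the set of pairs $(\eps,p)$ with $p(v)=v^3+p_1v+p_0$, such that $p$ and $p-4\eps^3$ have simple roots. To $(\eps,p)\in U$ we associate the smooth plane cubic with three marked points
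\begin{equation}\label{eq:family}
A\colon\ (u-\eps)^2(u+2\eps)=p(v),\qquad P=A\cap\{u=2\eps\}.
\end{equation}
The equation of $A$ can be rewritten as $(u+\eps)^2(u-2\eps)=p(v)-4\eps^3$. Hence $(A,P)\in F$ with $\pi=v$. The branch points of $v$ are the roots of $p$ and of $p-4\eps^3$. For $\eps=0$, the map $v$ is a cyclic cover ramified at $P$, so that $A\setminus P\cong X_0$.

\begin{lemm}\label{lemm:dominant}
The map $U\to F$ is dominant.
\end{lemm}

\begin{proof}
The $j$-invariant of $A$ is not constant, because a nodal cubic appears for $p=v^3-3v$ and $4\eps^3=2$. As $U$ is irreducible, it suffices to find a curve in the image on which $j$ is constant. For $p_1=0$, the cubic is a cyclic cover of the $u$-line with three branch points, so $j=0$, and $P$ is the fiber over $2\eps$. The cross-ratio of these four points is not constant, since it degenerates for $\eps=1$ and $p_0\to0$. A pair $(A,P)$ has finitely many automorphisms and hence gives rise to finitely many such cross-ratios.
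\end{proof}

We take $(0,v^3-3v)$ as the base point of $U$ and identify the fiber over it with $X_0$. The three branch points are real, so the preimage of $\RR\cup\{\infty\}$ under $v$ is the union of the edges of $\Delta$. Using the action of $G$, we arrange that the edge over $[-\sqrt3,0]$ on which $u$ is real is $c_1$. The other two edges over this interval are then $c_2$ and $c_3$. Let $\Gamma$ be the monodromy group of the family \eqref{eq:family}, a subgroup of the mapping class group of $X_0$.

\begin{prop}\label{prop:monodromy}
The group $\Gamma$ is contained in the group generated by $G$ and $\tau$. In particular, it preserves $\calB$.
\end{prop}

\begin{proof}
\emph{Generators:} The fundamental group of $U'=U\cap\{p_1\neq0\}$ surjects onto that of $U$. On $U'$ the two critical values of $p$ are distinct and non-zero. So $(\eps,p)\mapsto p$ is a fiber bundle whose fiber is a plane with six punctures, and $\eps=0$ is a section. Thus $\pi_1(U')$ is generated by loops in the section and in the fiber over $v^3-3v$. Along the section all surfaces are isomorphic to $X_0$, so these loops have monodromy in $G$.

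The fundamental group of the fiber is generated by six loops, which run radially from $0$ to the six points with $4\eps^3=\pm2$ and encircle them. The automorphism $(\eps,u,v)\mapsto(-\zeta\eps,-\zeta u,-v)$ of the family over this fiber permutes the loops transitively and acts on $X_0$ by an element of $G$. Hence it is enough to treat the loop along the real interval $0\le\eps<2^{-1/3}$.

\emph{The real loop:} For $0<\eps<2^{-1/3}$, consider the interval
\[ I_\eps=\bigl\{v\in[-\sqrt3,0]\ \big|\ v^3-3v\geq4\eps^3\bigr\}. \]
It joins two roots of $p-4\eps^3$ and shrinks to the point $-1$ as $\eps\to2^{-1/3}$. The monodromy is the lift of the half twist about $I_\eps$. Over an interior point of $I_\eps$, the equation of $A$ has one real solution $u>2\eps$ and two complex conjugate solutions. Over the endpoints, these become $2\eps$ and the double solution $-\eps$. Therefore $v^{-1}(I_\eps)$ is the disjoint union of an arc $e_\eps$ between two marked points and a simple closed curve $\alpha_\eps$. The lift of the half twist is the product of the half twist about $e_\eps$ and the Dehn twist about $\alpha_\eps$, with the same handedness.

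It remains to let $\eps\to0$. Then $e_\eps$ tends to $c_1$, and $\alpha_\eps$ tends to $c_2\cup c_3$. Near each end of $c_1$, the function $u$ is a local coordinate on $A$ for all small $\eps$. In this coordinate, the marked point is $2\eps$ and $e_\eps$ is the ray $u\geq2\eps$. The curve $\alpha_\eps$ is the branch of a hyperbola that passes through $-\eps$ and is asymptotic to the rays $\zeta^{\pm1}\RR_{>0}$. So it passes the marked point on the side away from $e_\eps$. Hence $(e_\eps,\alpha_\eps)$ is isotopic to $(c_1,\alpha)$, and the monodromy is $\tau^{\pm1}$.
\end{proof}

The family \eqref{eq:family} defines a $\Gamma$-equivariant holomorphic map from the universal cover of $U$ to $\calT$. By Lemma~\ref{lemm:dominant}, its image lies in a unique irreducible component of the preimage of $F$. We denote this component by $\calT_F$. It is invariant under $\Gamma$.

\begin{lemm}\label{lemm:proper}
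The map $\calT_F/\Gamma\to\calM_{1,3}$ is proper.
\end{lemm}

\begin{proof}
Let $\Gamma_F$ be the full stabilizer of $\calT_F$. The quotient $\calT_F/\Gamma_F$ is the normalization of $F$, so we only need $\Gamma\subset\Gamma_F$ to have finite index. Over a smooth dense Zariski open subset $F^\circ\subset F$, the map $\calT_F\to F$ is a connected unramified Galois covering. Its group is the quotient of $\Gamma_F$ by a finite subgroup. The preimage of $F^\circ$ in $U$ is a smooth connected variety that dominates $F^\circ$. Hence the image of its fundamental group has finite index in $\pi_1(F^\circ)$, which proves the claim.
\end{proof}

\section{Earthquakes}\label{sec:earthquakes}

We now know that $\Gamma$ acts on both $\calB$ and $\calT_F$. In this section, we deduce that the two manifolds determine the same set of measured laminations.

\subsection{Preliminaries about measured laminations}

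Let $\ML$ be the space of compactly supported measured laminations, identified with the space of measured foliations. For $X\in\calT$, let $Q(X)\cong\CC^3$ be the space of integrable holomorphic quadratic differentials with the $L^1$-norm. We write $\hor(q)$ and $\ver(q)=\hor(-q)$ for the two foliations of $q$. We will use the following standard results.

\begin{itemize}
\item[(i)] The map $\hor\colon Q(X)\to\ML$ is a homeomorphism \cite{HubbardMasur,Gardiner}. If $q_\mu$ denotes the preimage of $\mu$, the extremal length is $\Ext_X(\mu)=\|q_\mu\|$. It is a $C^1$-function of $X$, and its derivative along a Beltrami differential $\eta$ is $\mathrm{Re}\int\eta\,q_\mu$, up to a universal non-zero real factor \cite{Gardiner}.

\item[(ii)] We have $i(\mu,\nu)^2\le\Ext_X(\mu)\Ext_X(\nu)$. For $\mu,\nu\ne0$, equality holds exactly when $q_\nu$ is a negative multiple of $q_\mu$. The two foliations of a differential $q\neq0$ jointly fill the surface and determine the marked pair $(X,q)$ \cite{GardinerMasur}.

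\item[(iii)] Let $q\neq0$. For almost all $\theta$, the lamination $\hor(e^{i\theta}q)$ is filling and uniquely ergodic, and the Teichm\"uller ray that contracts it returns to a compact subset of moduli space at arbitrarily large times \cite{KMS,Masur}.

\item[(iv)] For $Y\in\calT$, the left earthquake map $\mu\mapsto E_\mu Y$ is a homeomorphism $\ML\to\calT$ \cite{Kerckhoff,Thurston}. For all $\xi\in\ML$, it satisfies (see \cite{BonsanteSchlenker})
\begin{equation}\label{eq:earthquake}
\bigl|\ell_\xi(E_\mu Y)-i(\mu,\xi)\bigr|\le\ell_\xi(Y).
\end{equation}
\end{itemize}

For $X\in\calT_F$, let $Q_F(X)\subset Q(X)$ consist of $0$ and the differentials whose Teichm\"uller disc lies in $\calT_F$. This set is invariant under $\CC^\times$. By Theorem~\ref{theo:MMW}, it is the preimage of $\calT_F$ under Teichm\"uller's homeomorphism $Q(X)\to\calT$. In particular, it is closed in $Q(X)$ and a topological manifold of dimension four.

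\subsection{The laminations of the flex surface}

Let $\gamma$ be the multicurve $\alpha+\beta$. We define $\calL\subset\ML$ as the closure of the set of all multiples $t\varphi(\gamma)$ with $t\geq0$ and $\varphi\in\Gamma$.

\begin{prop}\label{prop:L}
For every $X\in\calT_F$, we have $\hor(Q_F(X))=\calL$. For every $Y\in\calB$, the map $\mu\mapsto E_\mu Y$ is a homeomorphism $\calL\to\calB$.
\end{prop}

\begin{proof}
First we show that $\mu=\hor(q)$ lies in $\calL$ for $q\in Q_F(X)$. As $\calL$ is closed, we may assume that $\mu$ has the properties listed in (iii). The ray that contracts $\mu$ lies in $\calT_F$. By Lemma~\ref{lemm:proper}, there are points $X_n$ on it and elements $\varphi_n\in\Gamma$, such that $\Ext_{X_n}(\mu)\to0$ and $\varphi_n^{-1}X_n$ stays in a compact set. Then (ii) gives
\[ i(\varphi_n(\gamma),\mu)^2\le\Ext_{\varphi_n^{-1}X_n}(\gamma)\,\Ext_{X_n}(\mu)\longrightarrow0. \]
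The integral multicurves $\varphi_n(\gamma)$ stay away from $0$. After multiplying by bounded factors and passing to a subsequence, they converge to some $\nu\in\calL\setminus\{0\}$ with $i(\nu,\mu)=0$. Since $\mu$ is filling and uniquely ergodic, it is a multiple of $\nu$.

By Theorem~\ref{theo:lengths}, the earthquakes along multiples of $\gamma$ preserve $\calB$. By Proposition~\ref{prop:monodromy} and continuity, the same holds for all $\mu\in\calL$. Thus the earthquake map at $Y$ embeds the closed sets $\hor(Q_F(X))\subset\calL$ as closed subsets of $\calB$. The smaller one is a manifold of dimension four, so its image is open by invariance of domain. As $\calB$ is connected, both images are equal to $\calB$.
\end{proof}

The next lemma is proved by the minimization argument of Gardiner and Masur \cite{GardinerMasur}, carried out inside $\calT_F$.

\begin{lemm}\label{lemm:pair}
Let $X\in\calT$ and $0\neq q\in Q(X)$. If $\hor(q)$ and $\ver(q)$ lie in $\calL$, then $X\in\calT_F$ and $q\in Q_F(X)$.
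\end{lemm}

\begin{proof}
Put $\mu=\hor(q)$ and $\nu=\ver(q)$. These laminations jointly fill, so $\ell_\mu+\ell_\nu$ is proper on $\calT$ by (iv). The hyperbolic area is $6\pi$, whence $\ell_\xi^2\le6\pi\Ext(\xi)$. So $\Ext(\mu)+\Ext(\nu)$ is proper as well, and its restriction to $\calT_F$ attains a minimum at some point $X'$.

By (i), the differentials $q_1=q_\mu$ and $q_2=-q_\nu$ on $X'$ agree as linear forms on the complex tangent space of $\calT_F$. Both lie in $Q_F(X')$ by Proposition~\ref{prop:L}. In particular, $\bar q_1/|q_1|$ is tangent to $\calT_F$, and
\[ \|q_1\|=\int q_2\,\frac{\bar q_1}{|q_1|}\le\|q_2\|. \]
By symmetry, equality holds. Hence the meromorphic function $q_2/q_1$ is non-negative, thus constant, and equal to $1$. So $q_1$ has the same two foliations as $q$, and $(X',q_1)=(X,q)$ by (ii).
\end{proof}

\section{Grafting and uniformization}\label{sec:grafting}

In this section, we prove that $\calB=\calT_F$ by passing to complex projective structures.

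\subsection{Preliminaries about projective structures}

Let $\calP$ be the space of marked complex projective structures whose Schwarzian derivative, relative to the Fuchsian structure, is integrable. It is a complex manifold with a holomorphic projection $\varpi\colon\calP\to\calT$, whose fiber over $X$ is an affine space modeled on $Q(X)$. The holonomy map $\hol$ from $\calP$ to the $\PGL(2,\CC)$-character variety is holomorphic and locally injective \cite{Hejhal,Luo}. By a theorem of Thurston, grafting is a homeomorphism
\[ \Gr\colon\ \calT\times\ML\to\calP, \]
see \cite{KamishimaTan,McMullen}. For a weighted multicurve $\mu$, the surface $\Gr(Y,\mu)$ is obtained from $Y$ by inserting a flat cylinder along each component, with height equal to the weight. Its holonomy is obtained by bending: the holonomy of $E_{t\mu}Y$ extends to an entire function of $t$, and $\hol(\Gr(Y,\mu))$ is its value at an imaginary parameter.

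Let $X=\varpi(\Gr(Y,\mu))$. We need the well-known estimates (cf.\ \cite{McMullen})
\begin{equation}\label{eq:grafting}
\Ext_X(\mu)\le\ell_\mu(Y),\qquad \ell_\xi(Y)^2\le\bigl(\ell_\mu(Y)+6\pi\bigr)\Ext_X(\xi)\quad\text{for all }\xi\in\ML.
\end{equation}
By continuity, it suffices to check them for weighted simple closed curves. The first one is then given by the modulus of the inserted cylinder. For the second one, note that the grafted metric on $X$ has area $\ell_\mu(Y)+6\pi$, and that collapsing the cylinder does not increase lengths.

\subsection{Proof of the main theorem}

Put $\calW=\Gr(\calB\times\calL)\subset\calP$.

\begin{lemm}\label{lemm:analytic}
The set $\calW$ is a closed complex analytic subset of $\calP$ of pure dimension four.
\end{lemm}

\begin{proof}
Let $Z$ be the Zariski closure of the set of holonomies of points of $\calB$. The holonomy is a rational function of $m$, so $\dim_\CC Z\le4$. Hence $\calV=\hol^{-1}(Z)$ is an analytic set of dimension at most four. Let $Y\in\calB$ and let $\mu\in\calL$ be a weighted multicurve. The holonomy of $E_{t\mu}Y$ lies in $Z$ for all $t\geq0$, and therefore for all $t\in\CC$. Such $\mu$ are dense in $\calL$, so $\calW\subset\calV$.

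By Proposition~\ref{prop:L}, $\calW$ is closed in $\calP$ and homeomorphic to $\RR^8$. Let $\calV^\circ$ be the set of smooth points of $\calV$ of dimension four. Its complement in $\calV$ has real dimension at most six, so $\calW\cap\calV^\circ$ is dense in $\calW$. This intersection is closed in $\calV^\circ$, and it is open by invariance of domain. Thus $\calW$ is the closure of a union of connected components of $\calV^\circ$, that is, a union of four-dimensional irreducible components of $\calV$.
\end{proof}

The limit argument in the following proof is a version, for punctured surfaces, of a theorem of Dumas \cite{Dumas} on projective structures that diverge over a fixed Riemann surface.

\begin{theo}\label{theo:main}
The Birkhoff locus $\calB$ is equal to $\calT_F$.
\end{theo}

\begin{proof}
Both are closed connected submanifolds of $\calT$ of real dimension four. So it suffices to show that every $X\in\calB$ lies in $\calT_F$.

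\emph{A divergent sequence:} The fiber $\calW\cap\varpi^{-1}(X)$ contains $\Gr(X,0)$. By Lemma~\ref{lemm:analytic} and $\dim_\CC\calT=3$, it is an analytic subset of positive dimension in the affine space $\varpi^{-1}(X)$. Hence it is not compact. We obtain a sequence $(Y_n,\mu_n)\in\calB\times\calL$ that leaves every compact set and satisfies $\varpi(\Gr(Y_n,\mu_n))=X$. Put $L_n=\ell_{\mu_n}(Y_n)$. By \eqref{eq:grafting}, a bound on $L_n$ would confine $\mu_n$ and $Y_n$ to compact sets. Therefore $L_n\to\infty$.

\emph{The limit:} By Proposition~\ref{prop:L}, we can write $Y_n=E_{\nu_n}X_0$ with $\nu_n\in\calL$. It follows from \eqref{eq:earthquake} and \eqref{eq:grafting} that $\mu_n/\sqrt{L_n}$ and $\nu_n/\sqrt{L_n}$ are bounded in $\ML$. Along a subsequence they converge to laminations $\mu,\nu\in\calL$ with
\[ \Ext_X(\mu)\le1,\qquad i(\nu,\xi)^2\le\Ext_X(\xi)\quad\text{for all }\xi\in\ML. \]
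Moreover, \eqref{eq:earthquake} gives $|L_n-i(\nu_n,\mu_n)|\le\ell_{\mu_n}(X_0)=O(\sqrt{L_n})$. Hence $i(\mu,\nu)=1$.

Let $q\in Q(X)$ be the differential with $\hor(q)=\nu$. The choice $\xi=\ver(q)$ yields $\|q\|^2\le\|q\|$, so that $\Ext_X(\nu)\le1$. We arrive at
\[ 1=i(\mu,\nu)^2\le\Ext_X(\mu)\Ext_X(\nu)\le1. \]
By the equality case in (ii), $\mu=\ver(q)$. Thus both foliations of $q$ lie in $\calL$, and Lemma~\ref{lemm:pair} shows $X\in\calT_F$.
\end{proof}

\begin{coro}\label{coro:markov}
In terms of the $\lambda$-lengths for horocycles of length one, $\calT_F$ is the set of all $(a_i,b_i,c_i)\in\RR_{>0}^9$, such that all row and column sums of the matrix \eqref{eq:matrix} have the same value $s$, and
\[ c_1^2+c_2^2+c_3^2+s=c_1c_2c_3. \]
\end{coro}

\begin{proof}
Suppose that all row and column sums are equal to $s$. Dividing the $\lambda$-lengths by $\sqrt s$ gives the normalized $\lambda$-lengths of a point of $\calB$. By Proposition~\ref{prop:identities}, the given ones belong to horocycles of length one if and only if $h=\sqrt s$. By \eqref{eq:h}, this is the stated equation. Every point of $\calB$ arises in this way, since $\hl=h\lambda$ for all nine edges.
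\end{proof}

\begin{exam}
At $X_0$ all nine coordinates of Corollary~\ref{coro:markov} are equal to $6$, and $s=108$. The involution $z\mapsto-z$ exchanges $b_i$ and $c_i$. On its fixed locus in $\calT_F$ we have $s=\sum c_i^2$, so the numbers $x_i=c_i/2$ satisfy the Markov equation $x_1^2+x_2^2+x_3^2=x_1x_2x_3$.
\end{exam}

\begin{exam}
Every positive doubly stochastic matrix with rational entries, such as
\[ \frac1{10}\begin{pmatrix}1&4&5\\2&5&3\\7&1&2\end{pmatrix}, \]
defines a Fuchsian subgroup of $\PGL(2,\QQ)$ that uniformizes a point of $F$. These points are dense in $F$.
\end{exam}

\section{Gothic differentials}\label{sec:gothic}

The gothic locus of \cite{MMW} consists of the canonical double covers of those differentials in $Q_F(X)$, $X\in\calT_F$, that have three simple poles and three simple zeros. In this last section, we describe all differentials tangent to $\calT_F$ by taking logarithmic limits of doubly stochastic matrices. The resulting condition is an instance of the positive tropicalization of a linear space \cite{AKW}.

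Recall that for $\mu\in\ML$ the $j$-th row of $W(\mu)$ is
\[ \bigl(\,i(\mu,b_j)+i(\mu,c_j),\quad i(\mu,a_j)+i(\mu,c_j),\quad i(\mu,a_j)+i(\mu,b_j)\,\bigr). \]
For a diagonal $\sigma$, we denote by $\Pi_\sigma$ the corresponding permutation matrix.

\begin{prop}\label{prop:balanced}
A lamination $\mu\in\ML$ lies in $\calL$ if and only if $W(\mu)$ is balanced.
\end{prop}

\begin{proof}
For every edge $e$ of $\Delta$ and every $\nu\in\ML$, we have $i(\nu,\beta_e)=2i(\nu,e)$. Hence \eqref{eq:loop} and \eqref{eq:earthquake} give
\begin{equation}\label{eq:log}
2\log\hl_e(E_\nu X_0)=i(\nu,e)+O(1),
\end{equation}
uniformly in $\nu$.

First, let $\mu\in\calL$. Let $m(t)$ be the matrix \eqref{eq:matrix} of $E_{t\mu}X_0\in\calB$ for horocycles of length one. By \eqref{eq:log}, we have entrywise
\begin{equation}\label{eq:logm}
2\log m(t)=tW(\mu)+O(1).
\end{equation}
By Corollary~\ref{coro:markov} and Birkhoff's theorem \cite{Birkhoff}, $m(t)=\sum_\sigma r_\sigma\Pi_\sigma$ with $r_\sigma\geq0$. A given entry equals $r_\sigma+r_{\sigma'}$, where $\sigma$ and $\sigma'$ are the two diagonals through it. If $r_\sigma\geq r_{\sigma'}$, then it is at most twice as large as any entry on $\sigma$. Letting $t\to\infty$, we see that $W(\mu)$ is balanced.

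Conversely, let $W(\mu)$ be balanced and let $w_\sigma$ be its smallest entry on the diagonal $\sigma$. Then every entry is equal to $\max(w_\sigma,w_{\sigma'})$ for the two diagonals through it. So the matrix
\[ m(t)=\sum_\sigma e^{tw_\sigma/2}\,\Pi_\sigma,\qquad t\geq0, \]
satisfies \eqref{eq:logm}. All its row and column sums agree. It therefore defines a point $Y_t\in\calB$ together with horocycles, for which $2\log\lambda_e=t\,i(\mu,e)+O(1)$ for all edges $e$.

By \eqref{eq:corner}, the horocyclic arc opposite to $e$ in a triangle with sides $e,e',e''$ has length comparable to $\exp(-tn)$, where
\[ n=\tfrac12\bigl(i(\mu,e')+i(\mu,e'')-i(\mu,e)\bigr)\geq0 \]
is the measure of the leaves of $\mu$ that cut off this corner. No leaf of $\mu$ is a loop around a puncture, so $n=0$ for at least one corner at each puncture. Hence the lengths of the three horocycles are bounded away from $0$ and $\infty$, and $2\log\hl_e(Y_t)=t\,i(\mu,e)+O(1)$.

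Write $Y_t=E_{\nu_t}X_0$ with $\nu_t\in\calL$. Then \eqref{eq:log} shows $i(\nu_t/t,e)\to i(\mu,e)$ for all nine edges. These intersection numbers define a topological embedding $\ML\to\RR^9$. So $\nu_t/t\to\mu$, and $\mu\in\calL$.
\end{proof}

\begin{theo}\label{theo:gothic}
Let $X\in\calT$ and $0\neq q\in Q(X)$. The Teichm\"uller disc of $q$ lies in $\calT_F$ if and only if $W(\hor(q))$ and $W(\ver(q))$ are balanced.
\end{theo}

\begin{proof}
By Proposition~\ref{prop:L} and Lemma~\ref{lemm:pair}, the disc lies in $\calT_F$ exactly when both foliations lie in $\calL$. Now apply Proposition~\ref{prop:balanced}.
\end{proof}

In particular, take two integral multicurves that jointly fill and have balanced matrices, and place a unit square at each of their intersection points. The resulting half-translation surface generates a Teichm\"uller curve in $F$. Since the mapping class group permutes the components of the preimage of $F$ transitively, every half-translation surface tiled by unit squares, with its marked points at vertices, that generates a curve in $F$ arises in this way.

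\begin{exam}
The curve $\alpha$ meets each of $a_1,b_1,c_2,c_3$ once. The curve $\beta$ meets every $a_j$ and $b_j$ once, and $c_2,c_3$ twice. Hence
\[ W(\alpha)=\begin{pmatrix}1&1&2\\1&1&0\\1&1&0\end{pmatrix},\qquad
W(\beta)=\begin{pmatrix}1&1&2\\3&3&2\\3&3&2\end{pmatrix},\qquad
W(\alpha+\beta)=\begin{pmatrix}2&2&4\\4&4&2\\4&4&2\end{pmatrix}. \]
For $s,t\geq0$, the matrix $W(s\alpha+t\beta)$ is balanced if and only if $s=t$. Thus, on a surface $X\in\calT_F$, a Strebel differential with core curves $\alpha$ and $\beta$ is tangent to $\calT_F$ exactly when its two cylinders have the same height.
\end{exam}

\end{document}
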